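# Quasiconvexity, relaxation and homogenization under determinant constraints in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider planar elastic energies comparable to $|F|^p+\theta(\det F)$, $p\ge2$, where $\theta$ either blows up as $\det F\to0^+$ or imposes $\det F=1$. We prove that quasiconvexity is equivalent to weak lower semicontinuity, that the relaxation is given by the quasiconvex envelope, and that periodic composites of arbitrary geometry homogenize to the multicell formula. In particular, quasiconvex energies of this class have minimizers, which answers Ball's Problem 1 for this class. We also approximate finite-energy homeomorphisms, in norm and in energy, by piecewise affine ones. Area-preserving maps have area-preserving approximants.

## 1. Introduction

Christowiak and Kreisbeck [CK] homogenized a planar incompressible composite from finite plasticity and identified its effective density with the multicell formula. Their proof depends on the layered geometry and on the rigidity of one phase. The general theory does not apply, because its growth conditions exclude constraints on the determinant. We develop that theory in two dimensions.

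Fix $2\le p<\infty$ and a function $\theta:\mathbb R\to[0,\infty]$ of one of two types:

* **(C)** $\theta$ is finite and convex on $(0,\infty)$, $\theta(0^+)=\infty$, and $\theta=\infty$ on $(-\infty,0]$;
* **(I)** $\theta(1)=0$ and $\theta=\infty$ elsewhere.

Put $\Phi(F)=1+|F|^p+\theta(\det F)$ and $\Sigma=\{\Phi<\infty\}\subset\mathbb R^{2\times2}$. Let $W(y,F)\in[0,\infty]$ be measurable and $\mathbb Z^2$-periodic in $y$, continuous in $F\in\Sigma$, and satisfy
$$c^{-1}\Phi(F)-c\le W(y,F)\le c\,\Phi(F).\tag{1.1}$$
The multicell formula is
$$W_{\rm hom}(F)=\inf_{n\in\mathbb N}\ \inf\Big\{\frac1{n^2}\int_{(0,n)^2}W(y,\nabla v)\,dy:\ v\text{ Lipschitz},\ v(y)=Fy\text{ on }\partial(0,n)^2\Big\}.\tag{1.2}$$
If $W$ is independent of $y$, this is the quasiconvex envelope $W^{\rm qc}$, and $W$ is *quasiconvex* if $W=W^{\rm qc}$.

### Previous results

For finite integrands of $p$-growth, lower semicontinuity and relaxation are due to Morrey, Acerbi–Fusco and Dacorogna (see [Da]), and homogenization to Braides [Br] and Müller [M1]. With determinant constraints, Ball [B1] proved existence of minimizers for polyconvex energies. Problem 1 of his list [B2] asks for the same for quasiconvex energies that blow up as $\det F\to0^+$. The strongest results I know are the following.

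* Conti and Dolzmann [CD] proved the upper bound for the relaxation in every dimension, in case (I) and for submultiplicative $\theta$ in case (C). Their lower bound requires $W^{\rm qc}$ to be polyconvex. They identify a constraint-preserving cut-off as the missing tool.
* In the plane, Benešová–Kružík [BKr] and Benešová–Kampschulte [BKa] obtained cut-offs and lower semicontinuity along uniformly bi-Lipschitz and uniformly quasiconformal sequences, respectively. Astala, Faraco, Guerra, Koski and Kristensen [AFGKK] proved lower semicontinuity under a stronger condition, principal quasiconvexity, together with distortion bounds.
* Neukamm and Schäffner [NS] treated homogenization for small loads. Ruf and Schäffner [RS] proved the homogenization upper bound in case (I). They leave open the lower bound, the compressible upper bound, and whether Lipschitz and $W^{1,p}$ competitors give the same value in (1.2).
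* Planar Sobolev homeomorphisms can be approximated by diffeomorphisms [IKO, HP], but these results do not control small Jacobians. Bi-Lipschitz maps are treated in [DP]. Piecewise affine approximation with $\det\nabla u=1$ is stated as open in [RS].

### New results

Let $\Omega\subset\mathbb R^2$ be bounded and open. "PL" means affine on each triangle of a locally finite triangulation. Write
$$I_\varepsilon(u)=\int_\Omega W(x/\varepsilon,\nabla u)\,dx,\qquad I_{\rm hom}(u)=\int_\Omega W_{\rm hom}(\nabla u)\,dx.$$

**Theorem A (homogenization).** *Assume (1.1) and let $\varepsilon_j\to0$.*

1. *If $u_j\rightharpoonup u$ in $W^{1,p}(\Omega;\mathbb R^2)$, then $\liminf I_{\varepsilon_j}(u_j)\ge I_{\rm hom}(u)$.*
2. *For every $u\in W^{1,p}(\Omega;\mathbb R^2)$ there are $u_j\in u+W^{1,p}_0$ with $u_j\rightharpoonup u$ and $I_{\varepsilon_j}(u_j)\to I_{\rm hom}(u)$.*
3. *The value of (1.2) is unchanged if the competitors are all $W^{1,p}$ maps, or only PL homeomorphisms.*

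**Corollary B.** *Let $W=W(F)$ satisfy (1.1). The relaxation of $\int_\Omega W(\nabla u)$ is $\int_\Omega W^{\rm qc}(\nabla u)$. The functional is sequentially weakly lower semicontinuous on $W^{1,p}$ if and only if $W$ is quasiconvex. In that case it attains its minimum on $u_0+W_0^{1,p}$ for every $u_0$ of finite energy.*

The direct method then also gives minimizers for the usual mixed boundary conditions and dead loads on Lipschitz domains.

Write $J_u=\det\nabla u$. We say that $u:\Omega\to U$ has *degree one* if $U$ is open, $u\in W^{1,2}_{\rm loc}$, $J_u>0$ a.e., and $u$ is proper with topological degree $1$ at every point of $U$. This includes all $W^{1,2}$ homeomorphisms with $J_u>0$ a.e.

**Theorem C (approximation).** *Let $u:\Omega\to U$ have degree one, with $u\in W^{1,p}$ and $\Phi(\nabla u)\in L^1$. There are PL homeomorphisms $v_j:\Omega\to U$ in $u+W^{1,p}_0$ such that $v_j\to u$ uniformly and in $W^{1,p}$, and $\Phi(\nabla v_j)\to\Phi(\nabla u)$ in $L^1$. In case (I), $J_{v_j}=1$. If $u$ is the identity near a compact set $Z_0\subset\Omega$, then $v_j$ can be taken to be the identity on $Z_0$.*

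The last result is the missing cut-off. Let $Q=(-\frac12,\frac12)^2$ and $N_\delta=\{x:\big||x|_\infty-\frac12\big|<\delta\}$.

**Theorem D (cut-off).** *Let $0<\delta<1/20$, and let $A_j\to A$ be affine maps, all with gradients in $\Sigma$, including $A$. Let $u_j\in W^{1,p}(2Q;\mathbb R^2)$ satisfy $\Phi(\nabla u_j)\in L^1$ and $u_j\to A$ uniformly. For large $j$ there is a continuous $v_j\in W^{1,p}(2Q;\mathbb R^2)$ with*
$$v_j=u_j\ \text{ outside }N_{6\delta},\qquad v_j=A_j\ \text{ on }\partial Q,\qquad\int_{N_{6\delta}}\Phi(\nabla v_j)\le C\int_{N_{6\delta}}\Phi(\nabla u_j).$$
*The constant depends only on $p$, $\theta$ and $\nabla A$.*

The proofs are two-dimensional and use both bounds in (1.1). The perfectly rigid model of [CK] is therefore not covered. Its versions with finite stiffness $K$ are covered, for any periodic arrangement of phases and slip systems $(s,m)$. For example, on $\{\det F=1\}$ one may take $K\operatorname{dist}^2(F,SO(2))$ in one phase and $|Fm|^2+K(|Fs|-1)^2$ in the other.

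**Method.** We triangulate the source just finely enough that the images of the triangles are small compared with a target scale $\sigma$. The mesh size $h$ then satisfies $\sigma/h\le CM|\nabla u|$, where $M$ is the maximal operator. We redraw the image triangulation so that cells keep their areas and each triangle becomes a $C\sigma$-Lipschitz image of a unit triangle. The main point, Lemma 3.1, is that $C$ is independent of the number of cells and of their areas. The new gradient is bounded by $CM|\nabla u|$. The new Jacobian is a local average of the old one, so Jensen's inequality controls $\theta$.

## 2. Preliminaries

Open sets in Sections 2–4 have finite area. We write $a\approx b$ for $C^{-1}b\le a\le Cb$.

Let $u\in W^{1,2}_{\rm loc}(\Omega;\mathbb R^2)$ with $J_u>0$ a.e. The following facts are classical [FG, HK]. The map $u$ is continuous and a.e. differentiable, and its components obey the maximum and minimum principles. For open $G\Subset\Omega$ and Borel sets $B$ disjoint from $u(\partial G)$,
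$$\int_{G\cap u^{-1}(B)}J_u\,dx=\int_B\deg(u,G,y)\,dy.\tag{2.1}$$
In particular, a map of degree one pushes $J_u\,dx$ forward to Lebesgue measure on $U$.

The oscillation of $u$ on a disc is controlled by the integral of $|\nabla u|$ over almost every larger concentric circle. Hence families of such maps that are bounded in $W^{1,2}$ are locally equicontinuous. Also, if $|x'-x|\le\rho$ and $B(x,2\rho)\subset\Omega$, then
$$|u(x')-u(x)|\le\frac C\rho\int_{B(x,2\rho)}|\nabla u|.\tag{2.2}$$

We use two theorems from topology.

**(T1)** (Youngs [Y], Siebenmann [S].) A proper surjection between open planar sets, whose fibres are continua not separating the plane, can be approximated by homeomorphisms within any positive continuous function.

**(T2)** (Edwards–Kirby [EK, Theorem 5.1].) Let $K\subset G\subset\mathbb R^2$, with $K$ compact and $G$ open. Suppose embeddings $e_j:G\to\mathbb R^2$ converge uniformly to the identity. For large $j$ there are embeddings $e_j'$, converging uniformly to the identity, that equal the identity on $K$ and equal $e_j$ outside a fixed compact subset of $G$.

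**Lemma 2.1.** *A map $u:\Omega\to U$ of degree one has connected fibres. It can be approximated within any positive continuous function by orientation-preserving homeomorphisms $\Omega\to U$.*

*Proof.* Let $B\Subset U$ be open and connected. By (2.1), $u$ has positive degree over $B$ on each component of $u^{-1}(B)$, and these degrees add up to $1$. So $u^{-1}(B)$ is connected. Taking discs about $y$ shows that $u^{-1}(y)$ is a continuum. Taking a punctured disc shows that it does not separate the plane. Apply (T1). A close approximation is properly homotopic to $u$, so it preserves orientation. ∎

**Meshes.** A *gauge* on an open set $G$ is a 1-Lipschitz function $h$ with $0<h\le\operatorname{dist}(\cdot,\partial G)$. For $0<c\le10^{-3}$, take the maximal dyadic squares $S\subset G$ of side at most $c\inf_Sh$. Their sides are at least $ch/3$ on $S$, and touching squares have side ratio at most $2$. Join the centre of each square to all corners of squares on its boundary. This gives a locally finite triangulation of $G$ by right isosceles triangles, the *mesh of size $ch$*.

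The *flags* of a triangulation are the triangles of its barycentric subdivision. The *dual cell* $V_z$ of a vertex $z$ is the union of the flags containing $z$.

The next lemma is a PL version of Moser's theorem on volume forms.

**Lemma 2.2.** *Let a polygon carry a finite triangulation. Let $\rho_0,\rho_1$ be constant on its triangles, with values in $[\Lambda^{-1},\Lambda]$ and equal integrals. There is a PL self-homeomorphism, equal to the identity on the boundary, that pushes $\rho_0\,dx$ to $\rho_1\,dx$. Its bi-Lipschitz constant depends only on $\Lambda$ and the similarity class of the triangulation.*

*Proof.* Suppose first that the masses $\alpha,\beta$ of adjacent triangles $abc,abd$ are to become $\alpha',\beta'$, with the same sum. Let $\psi$ be affine on both triangles and send $a,b,c,d$ to $(-1,0),(1,0),(0,\alpha),(0,-\beta)$. Let $\psi'$ have the same values at these points, send the midpoint of $ab$ to $(0,\alpha-\alpha')$, and be affine on the four resulting triangles. The maps $\psi$ and $\psi'$ push the old and the new density, respectively, to Lebesgue measure on the same kite. So $(\psi')^{-1}\circ\psi$ performs the transfer and fixes the boundary of $abc\cup abd$.

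In general, transfer mass along a spanning tree of the dual graph. Do so in a bounded number of portions, small enough that all intermediate densities lie in $[(2\Lambda)^{-1},2\Lambda]$. ∎

## 3. Drawing a weighted disc

Let $\mathcal K_0$ be a triangulation of an open set and $\mathcal K$ its barycentric subdivision. Let $\mu$ have constant positive density on each dual cell $V_z$ of $\mathcal K$, and put $m_z=\mu(V_z)$.

The *standard map* of a simple edge path onto a segment, with given endpoints, is the following homeomorphism. It is affine on each half-edge of $\mathcal K$, and it gives a half-edge in $V_z$ a length proportional to $m_z$.

**Lemma 3.1.** *Let $D$ be a closed topological disc made of triangles of $\mathcal K_0$, with boundary divided into consecutive edge paths $\gamma_1,\dots,\gamma_k$. Let $R$ be a polygon with consecutive sides $E_1,\dots,E_k$, where straight angles are allowed. Assume*
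$$\sum_{z\in\partial D}m_z\le\tfrac12\mu(D).\tag{3.1}$$
*There is a PL homeomorphism $f:D\to R$ that restricts to the standard maps $\gamma_j\to E_j$, pushes $\mu|_D$ to a constant multiple of Lebesgue measure, and satisfies*
$$|\nabla f|\le C\,\frac{\operatorname{diam}R}{\operatorname{diam}\tau}\quad\text{on each triangle }\tau\subset D\text{ of }\mathcal K_0.$$
*The constant depends only on $k$, the similarity class of $R$ with its sides, and a lower bound for the angles of the triangles meeting $D$.*

*Proof.* Normalize $\mu(D)=\operatorname{diam}R=1$. We cut $D$ into a strip of quadrilaterals and draw them side by side as thin, roughly vertical slabs.

**Step 1: the strip.** We use the classical tour between a spanning tree and its dual tree [Mu].

Since $\mathcal K$ is a barycentric subdivision, its vertices in the interior of $D$ span a connected graph. One of them is adjacent to the initial point $z_0$ of $\gamma_1$. Let $T$ be a spanning tree of that graph together with one edge to $z_0$. The edges in $D$ outside $T\cup\partial D$ are dual to a tree $T^*$ spanning the triangles of $\mathcal K$ in $D$. Draw $T^*$ through barycentres and edge midpoints.

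Each flag of $\mathcal K$ in $D$ has exactly one side, its *base*, in one of the graphs $T\cup\partial D$ and $T^*$. The opposite vertex, its *apex*, lies in the other graph. Cut the flag along the median from the apex. Add the half of the median next to the apex, as a *spur*, to the graph containing the apex. Call the enlarged and subdivided graphs $\Gamma^+\supset T\cup\partial D$ and $\Gamma^-\supset T^*$.

Each half-flag is now a quadrilateral, with a straight angle at the tip of the spur. It has one side in $\Gamma^+$, the opposite side in $\Gamma^-$, and two *rungs* joining them. The rungs divide the annulus between $\Gamma^+$ and $\Gamma^-$ into these quadrilaterals, in cyclic order $S_1,\dots,S_n$. Let $S_i$ have rungs $a_{i-1}b_{i-1}$ and $a_ib_i$, with $a_i\in\Gamma^+$ and $b_i\in\Gamma^-$. Number them so that $a_0=z_0$ and $a_0a_1$ is the first edge of $\gamma_1$.

Cut $D$ along $a_0b_0$ to obtain a disc $D'$, in which $a_0\ne a_n$ and $b_0=b_n$. Then $\Gamma^+$ is a tree, which we root at $a_n$. We root $\Gamma^-$ at $b_0$. The sequence $(b_i)$ walks around $\Gamma^-$. The sequence $(a_i)$ first follows $\partial D$, going out and back along the spurs it meets. On reaching $a_n$ it walks around the tree $T^+$, which consists of $T$ and all spurs attached to $T$, including those at $z_0$.

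**Step 2: widths and heights.** Put $\mu_i=\mu(S_i)$. Each edge $q\subset\partial D$ of $\Gamma^+$ lies in one dual cell $V_z$. Let $\mathcal I(q)$ index the quadrilateral along $q$ and those along the spurs at the terminal point of $q$, omitting the spurs at $a_n$. These quadrilaterals are bounded in number and lie in $V_z$. For a small constant $\lambda$, set
$$\omega_i=\frac{\lambda m_z}{\#\mathcal I(q)}\quad(i\in\mathcal I(q)),\qquad\omega_i=\lambda\mu_i\quad(S_i\text{ along }T^+).$$
Then $\omega_i\approx\lambda\mu_i$. Fix $\lambda$ so that $(k+4)\omega_i\le\mu_i/2$ for all $i$. Give each edge $e$ of $\Gamma^\pm$ the weight $\omega_e$ equal to the sum of the $\omega_i$ along it. By (3.1), the total weight of $T^+$ is at least $\lambda/2$.

Consider any rooted tree with positive edge weights of total $\omega$, and let $H>0$. Write $\omega(z)$ for the weight of the subtree below $z$. Define $\zeta(\text{root})=H$ and, for an edge $e$ from a parent $z'$ to a child $z$,
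$$\zeta(z)=\zeta(z')\,\frac{\omega(z)}{\omega(z)+\omega_e},\qquad L_e=[\zeta(z),\zeta(z')].$$
Induction from the leaves shows that $e$ and the subtree below $z$ together contribute the constant $(\omega(z)+\omega_e)/\zeta(z')$ on $[0,\zeta(z')]$ to the following sum. Hence
$$\sum_e\frac{\omega_e}{|L_e|}\mathbf 1_{L_e}=\frac\omega H\quad\text{a.e. on }[0,H].\tag{3.2}$$

Define a height $t$ on $\Gamma^\pm$, affine on edges, as follows.

* On $\Gamma^-$, let $t=-2-\zeta$ with $H=1$.
* On $T^+$, let $t=2+\zeta$ with $H=k$.
* On $\gamma_j$, let $t$ be the standard map onto $[j+1,j+2]$.
* Each remaining spur is attached at the terminal point of a boundary edge $q$. Give its tip the height of the initial point of $q$.

On both trees, $|t|\ge2$, and $|t|$ strictly increases towards the root.

**Step 3: the slabs.** Let $\Pi_i$ be the polygon in the $(x,t)$-plane with left and right boundary chains
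$$(0,t(b_{i-1})),\ (0,-1),\ (0,0),\ (0,1),\ (0,t(a_{i-1})),$$
$$(\omega_i,t(b_i)),\ (\omega_i,-1),\ (\omega_i^0,0),\ (\omega_i,1),\ (\omega_i,t(a_i)).$$
Its area is $\omega_i^0$ plus a positive term at most $(k+4)\omega_i$. Choose $\omega_i^0\in[\mu_i/2,\mu_i]$ so that $|\Pi_i|=\mu_i$. Joining corresponding vertices and adding diagonals divides $\Pi_i$ into eight triangles. Each has bounded diameter and area $\approx\mu_i$.

Identify $S_i$ affinely with a reference half-flag. Map this onto $[0,1]\times[-2,2]$ by a PL homeomorphism that is affine on the four sides, chosen once for each labelling of the corners. Then map the rectangle, divided at integer heights and along diagonals, simplicially onto $\Pi_i$. Precomposing with a map from Lemma 2.2 on the reference half-flag, we obtain a PL homeomorphism $S_i\to\Pi_i$ with these properties:

* It pushes $\mu$ to Lebesgue measure and has gradient at most $C/\operatorname{diam}S_i$.
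* It maps $a_{i-1}a_i$ and $b_{i-1}b_i$ affinely onto the top and bottom sides.
* It maps the four quarters of each rung affinely onto the four segments of the corresponding chain.

Let $[\xi_i(t),\xi_i(t)+\ell_i(t)]$ be the horizontal section of $\Pi_i$, with $\ell_i=0$ outside its range of heights. The functions $\ell_i$ are continuous and PL, and $|\xi_i'|\le|\ell_i'|$. For $t\ge1$, $\ell_i$ equals $\omega_i$ until it falls linearly to zero over the height interval of $a_{i-1}a_i$. The behaviour for $t\le-1$ is symmetric. Put
$$X_i=\ell_1+\dots+\ell_i,\qquad X_0=0,\qquad g=X_n.$$

By (3.2), the slabs contribute a constant total slope on $[-3,-2]$, and those along $T^+$ contribute a constant total slope on $[2,k+2]$. On the height interval of a boundary edge $q\subset\gamma_j\cap V_z$, the remaining slabs contribute $-\lambda m_z/|t(q)|$. This is independent of $q\subset\gamma_j$, by the definition of the standard map. On these ranges all slopes have the same sign. On $[-1,1]$ we have $|\ell_i'|\le\mu_i$. It follows that
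$$\sum_i|\ell_i'|\le C,\tag{3.3}$$
and that $g$ is affine between consecutive integers. Moreover $g(-3)=g(k+2)=0$. At the integers in between, $g\approx1$, because $T^+$ has weight at least $\lambda/2$.

Compose the map $S_i\to\Pi_i$ with the shear
$$(x,t)\mapsto(x-\xi_i(t)+X_{i-1}(t),\,t),$$
and call the result $f_i$. The shear is PL and preserves area. By (3.3) it is uniformly Lipschitz.

**Step 4: the slabs fit together.** Both $f_i$ and $f_{i+1}$ send the rung $a_ib_i$ to the curve $x=X_i(t)$, with the same parametrization.

An interior edge of $\Gamma^+$ is traversed away from the root at some step $i$, and back at a step $j>i$. On this edge, $f_i=(X_i(t),t)$ and $f_j=(X_{j-1}(t),t)$. Between these steps the walk stays in the subtree below $a_i$. So $\ell_l(t)=0$ for $i<l<j$ and $t\ge t(a_i)$, and the two maps agree. The same argument applies to $\Gamma^-$.

If $a_{j-1}a_j\subset\partial D$, all earlier $a_l$ have height at most $t(a_{j-1})$. So $X_{j-1}=0$ on the height interval of this edge, and $f_j=(0,t)$ on the edge.

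The $f_i$ therefore define a PL map on $D'$. It maps $\partial D'$ homeomorphically onto the boundary of
$$P=\{(x,t):-3\le t\le k+2,\ 0\le x\le g(t)\}.$$
The first rung and $\partial D$ go to the left side, and the last rung goes to the right side. All affine pieces are nondegenerate and have the same orientation. So the map is open in the interior, and by degree a generic point has one preimage if it lies in $P$ and none otherwise. Hence it is a homeomorphism $D'\to P$.

**Step 5: closing the cut.** Let $P_k$ be the polygon obtained when $g=1$ at the integers $-2,\dots,k+1$. Cutting at integer heights and along diagonals gives a uniformly bi-Lipschitz simplicial map $P\to P_k$ that preserves $t$. The two banks of the cut go to arcs of $\partial P_k$ with parametrizations depending only on $k$. Identifying these arcs yields a PL disc depending only on $k$. Fix a PL homeomorphism of this disc onto $R$ that maps $\{0\}\times[j+1,j+2]$ affinely onto $E_j$.

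The composite $D\to R$ has the required boundary values and gradient bound. It pushes $\mu$ to a density $\approx1$ that is constant on the triangles of a fixed triangulation of $R$. Lemma 2.2 makes this density constant. ∎

## 4. Redrawing a homeomorphism

**Proposition 4.1.** *There are absolute constants $\eta\in(0,10^{-2})$ and $C$ with the following property. Let $w:\Omega\to U$ be an orientation-preserving homeomorphism, $\sigma$ a gauge on $U$, and $s=\sigma\circ w$. Let $J\in L^1_{\rm loc}(\Omega)$ be positive. Suppose that some measure $\pi$ on $\Omega\times U$ has marginals $J\,dx$ and $dy$, and that*
$$|y-w(x)|\le\eta s(x)\qquad\pi\text{-a.e.}\tag{4.1}$$
*Let $\varrho(x)$ be the distance from $x$ to $w^{-1}(\partial B(w(x),4\eta s(x)))$. Then there is a PL homeomorphism $v:\Omega\to U$ such that:*

* (a) *$|v-w|\le s/2$;*
* (b) *$\Omega$ is partitioned into polygons on each of which $J_v$ equals the mean of $J$;*
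* (c) *$|\nabla v|\le Cs/\varrho$.*

***Relative version.*** *Let $Z\subset\Omega$ be compact, let $r=2^{-n}$ with $n\in\mathbb N$, and let $\mathcal A$ be a finite set of invertible affine maps with rational coefficients. Suppose that on each disc $B(y,3r)$ with $y\in w(Z)$ we have $\sigma=r$ and $w^{-1}=A^{-1}$ for some $A\in\mathcal A$. Let $O$ be the preimage of the union of these discs. Suppose that over $O$ we have $J=J_w$ and $y=w(x)$ $\pi$-a.e. Then we can arrange $v=w$ on $Z$, with (c) replaced by*
$$|\nabla v|\le Cs/\varrho+C_{\mathcal A}\mathbf 1_O,\tag{c$'$}$$
*where $C_{\mathcal A}$ depends only on $\mathcal A$.*

We will use (c) as follows. Let $u$ be a map as in Section 2, defined on $\Omega\cup B(x,2\varrho(x))$, with $|u-w|\le\eta s$ on $\Omega$. A point $x'$ realizing $\varrho(x)$ has $s(x')\le2s(x)$, so $|u(x')-u(x)|\ge\eta s(x)$. By (2.2),
$$\frac{s(x)}{\varrho(x)}\le\frac C{\varrho(x)^2}\int_{B(x,2\varrho(x))}|\nabla u|.\tag{4.2}$$

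*Proof.* We choose absolute constants $1\gg c_0\gg\kappa\gg\eta$, in this order.

**Step 1: the two meshes.** Define
$$h(x)=\inf\big\{\max(|x-x_1|,|x-x_2|):\ x_1,x_2\in\Omega,\ |w(x_1)-w(x_2)|\ge16\eta s(x_1)\big\}.$$
This function is 1-Lipschitz. No such pair lies in $B(x,\varrho(x))$, so $h\ge\varrho$. Taking $x_1=x$ shows that $B(x,h(x))$ lies in $\Omega$ and is mapped into $B(w(x),16\eta s(x))$. So $h$ is a gauge.

Let $\mathcal K_0$ be the mesh of size $10^{-3}h$, and $\mathcal K$ its barycentric subdivision. For $x\in\tau\in\mathcal K_0$,
$$\operatorname{diam}\tau\ge\varrho(x)/C,\qquad\operatorname{diam}w(\tau)\le32\eta s(x).\tag{4.3}$$
Let $\mu$ be obtained by averaging $J\,dx$ over each dual cell of $\mathcal K$. On each dual cell where $J$ is not a.e. constant, redistribute the first coordinate of $\pi$ uniformly. This gives a measure $\bar\pi$ with marginals $\mu$ and $dy$, satisfying (4.1) with $C\eta$ in place of $\eta$.

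In $U$, take the mesh of size $c_0\sigma$ and call its dual cells *coarse cells*. These cells, and the unions of two adjacent ones, have finitely many shapes up to similarity. Their sides, the *coarse edges*, form a graph with vertices of degree two or three. The gauge $\sigma$ is nearly constant on a cell and its neighbours, so we omit its argument.

**Step 2: copying the coarse graph into $\mathcal K_0$.** For a compact connected set $Y\subset U$, let $\Gamma(Y)$ consist of all edges of the triangles of $\mathcal K_0$ whose images meet $Y$. This is a finite connected graph.

Let $B_a$ be the closed disc of radius $\kappa\sigma$ about a coarse vertex $a$. For a coarse edge $E=ab$, let $E^\circ$ be the closure of $E\setminus(B_a\cup B_b)$. By (4.3), the only intersections among the graphs $\Gamma(B_a)$ and $\Gamma(E^\circ)$ occur when $a$ is an endpoint of $E$.

Choose a shortest path in $\Gamma(E^\circ)$ from $\Gamma(B_a)$ to $\Gamma(B_b)$. Two or three of these paths end in each $\Gamma(B_a)$. A minimal subtree of $\Gamma(B_a)$ containing their endpoints joins them to one vertex $z_a$, by possibly trivial paths that meet only at $z_a$. We obtain simple paths $\gamma_E$ from $z_a$ to $z_b$, disjoint except at common endpoints. Each $w(\gamma_E)$ lies within $2\kappa\sigma$ of $E$.

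For a coarse cell $R$, the paths belonging to its sides form a Jordan curve $\gamma_R$. Straight-line homotopies move $w(\gamma_E)$ to $E$ within the $2\kappa\sigma$-neighbourhood of $E$. So $w(\gamma_R)$ is positively oriented and encloses a region within $2\kappa\sigma$ of $R$. Let $D_R$ be the preimage of this closed region. It is a disc made of triangles of $\mathcal K_0$.

These discs tile $\Omega$. Indeed, let $y\in U$ lie on none of the curves, and add their winding numbers about $y$ over the cells meeting $B(y,\sigma(y)/4)$. Other cells contribute zero. Common edges cancel, and the homotopies of the remaining edges avoid $y$. So the sum is $1$.

**Step 3: drawing and correcting areas.** Put $\phi(R,R')=\bar\pi(D_R\times R')$. Then
$$\mu(D_R)-|R|=\sum_{R'\ne R}\big(\phi(R,R')-\phi(R',R)\big).$$
The measure $\bar\pi$ carries $D_R$ into the $3\kappa\sigma$-neighbourhood of $R$. So for $R'\ne R$, the number $\phi(R,R')$ vanishes unless the cells are adjacent, and it is at most $C(\kappa/c_0)|R|$. Likewise, $\bar\pi$ carries the dual cells centred on $\partial D_R$ into the $3\kappa\sigma$-neighbourhood of $\partial R$. Thus (3.1) holds when $\kappa/c_0$ is small.

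Lemma 3.1 gives maps $D_R\to R$ that agree on common paths. They form an orientation-preserving PL homeomorphism $f:\Omega\to U$. By (4.3), $|\nabla f|\le Cs/\varrho$. On $R$, the measure $f_\#\mu$ has constant density $\mu(D_R)/|R|$.

For each adjacent pair, transfer the net mass $\phi(R,R')-\phi(R',R)$ from $R$ to $R'$ by Lemma 2.2 on $R\cup R'$, keeping the density constant on each cell. Do this in a bounded number of rounds, with each cell used at most once per round. All densities stay in $[\frac12,2]$. The resulting PL homeomorphism $\psi$ has bounded gradient, moves points by at most $Cc_0\sigma$, and pushes $f_\#\mu$ to Lebesgue measure. Then $v=\psi\circ f$ satisfies (a)–(c).

**Step 4: the relative version.** Call a coarse edge *marked* if it comes within distance $r$ of $w(Z)$. Its preimage is a segment, near which $h\approx r$ with constants depending on $\mathcal A$. The endpoints of these segments and the nearby vertices of $\mathcal K_0$ lie in a lattice $(r/q)\mathbb Z^2$, where the integer $q$ depends only on $\mathcal A$. So only finitely many local configurations occur, up to translation and scaling by $r$.

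Before defining $\mathcal K$ and $\mu$, refine $\mathcal K_0$ so that these segments become edge paths. To do so, cut each triangle along the lines of the segments it meets. Then cone each piece, and each triangle with new boundary vertices, from its centroid. There are still finitely many local configurations. In particular, the new triangles have angles at least $1/C_{\mathcal A}$ and diameters at least $r/C_{\mathcal A}$. Every disc $D_R$ meeting one of them lies in $O$.

In Step 2, for marked $E=ab$, use a minimal subpath of $w^{-1}(E)$ joining $\Gamma(B_a)$ to $\Gamma(B_b)$. If all edges at $a$ are marked, take $z_a=w^{-1}(a)$ and complete the paths along those segments.

Call a coarse cell *frozen* if it meets $w(Z)$. For frozen cells and their neighbours we now have $D_R=w^{-1}(R)$ and $\bar\pi(D_R\times R)=\mu(D_R)=|R|$. No mass is transferred to or from these cells, so we take $\psi$ to be the identity on them.

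For frozen $R$, set $f=w$ on $D_R$. For a non-frozen neighbour $R$, prescribe $f=w$ on the sides shared with frozen cells, and the standard map on the other sides. After composition with $w^{-1}$, these boundary maps of $R$ belong, up to similarity, to a finite list depending on $\mathcal A$. Extend each by coning from the centre of $R$, and make it area-preserving by Lemma 2.2. Use Lemma 3.1 on all other cells. This proves (c′), and $v=w$ on $Z$. ∎

## 5. Proof of Theorem D

Write $u=A_j^{-1}\circ u_j$, so that $u\to\mathrm{id}$ uniformly. We suppress $j$ and take it large. Let $U=N_{5\delta}$ and $\Omega=u^{-1}(U)$. Then $u:\Omega\to U$ has degree one. Fix a dyadic $r\le\delta/10$ and put $\sigma=\min\{r,\operatorname{dist}(\cdot,\partial U)\}$.

Lemma 2.1 gives a homeomorphism $\Omega\to U$ within $\min\{\eta/2,1/j\}\,\sigma\circ u$ of $u$. Modify it by (T2), with $K=\overline{N_\delta}$ and $G=N_{2\delta}$. The image of a closed annulus under an embedding is determined by its boundary curves. So the result is again an orientation-preserving homeomorphism $w:\Omega\to U$. It satisfies
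$$w=\mathrm{id}\text{ on }N_\delta,\qquad\|w-\mathrm{id}\|_\infty\to0,\qquad|w-u|\le\eta\,\sigma\circ w.$$

We next construct $J$ and $\pi$. Let $H^\pm$ be the two components of $N_{3\delta}\setminus N_\delta$. Define $\bar u=\mathrm{id}$ on $N_{2\delta}$ and $\bar u=u$ elsewhere in $\Omega$. Put
$$J=1\text{ on }N_\delta,\qquad J=c^\pm\text{ on }H^\pm\cap N_{2\delta},\qquad J=J_u\text{ elsewhere}.$$
By (2.1), $\nu=\bar u_\#(J\,dx)$ is Lebesgue measure on $U\setminus(H^+\cup H^-)$. Choose the constants $c^\pm$ so that $\nu(H^\pm)=|H^\pm|$.

Let $S$ be either of the squares bounded by a component of $\partial N_{2\delta}$. The signed measure $u_\#(J_u\mathbf 1_S\,dx)-\mathbf 1_S\,dy$ has density bounded by $1$ and is supported in an $o(1)$-neighbourhood of $\partial S$. Its total mass is $\int_SJ_u-|S|$. Hence $c^\pm\to1$, and $\nu$ tends to Lebesgue measure in total variation. In case (I), $c^\pm=1$ exactly.

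Tile $H^\pm$, independently of $j$, by finitely many rectangles of diameter at most $\eta r/4$. On each of $H^\pm$, the mass errors of the tiles tend to zero and add up to zero. They are therefore balanced by flows of size $o(1)$ along a spanning tree of the adjacency graph. For large $j$, each tile can supply its outflow from its own mass. So $\nu$ can be transported to Lebesgue measure by moving mass only within $H^\pm$, over distances at most $\eta r/2$. Composing this transport with $\bar u$ gives a measure $\pi$ satisfying (4.1).

Apply the relative version of Proposition 4.1 with $Z=\partial Q$ and $\mathcal A=\{\mathrm{id}\}$. For large $j$ we have $\varrho\le r$, so the discs in (4.2) lie in $N_{6\delta}$. Thus
$$|\nabla v|\le C\big(1+M(\mathbf 1_{N_{6\delta}}|\nabla u|)\big)\quad\text{on }\Omega,$$
and the maximal theorem gives $\int_\Omega|\nabla v|^p\le C\int_{N_{6\delta}}(1+|\nabla u|^p)$.

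Put $\vartheta(t)=\theta(t\det\nabla A_j)$. By (b) and Jensen's inequality, for large $j$,
$$\int_\Omega\vartheta(J_v)\le\int_\Omega\vartheta(J)\le\int_{N_{6\delta}}\vartheta(J_u)+\big(\theta(\det\nabla A)+1\big)|N_{2\delta}|.$$

Finally, $|v-u|\le\sigma\circ w$ tends to zero at $\partial\Omega$. Extending $v$ by $u$ therefore gives a continuous $W^{1,p}$ map. Set $v_j=A_j\circ v$. ∎

## 6. Proof of Theorem C

We first make the map affine on most of its domain. The covering argument is as in [CD].

**Lemma 6.1.** *Let $u\in W^{1,p}(\Omega;\mathbb R^2)$ with $\Phi(\nabla u)\in L^1$, and let $\beta>0$. There are a finite disjoint union $Z\subset\Omega$ of closed squares and a map $\tilde u\in W^{1,p}$ with the following properties. The map $\tilde u$ equals $u$ outside a compact subset of $\Omega$, is affine with rational coefficients near each square of $Z$, and satisfies*
$$|\Omega\setminus Z|+\|\tilde u-u\|_\infty+\int_\Omega\Big(|\nabla\tilde u-\nabla u|^p+|\Phi(\nabla\tilde u)-\Phi(\nabla u)|\Big)<\beta.$$
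*If $u:\Omega\to U$ has degree one, so does $\tilde u:\Omega\to U$.*

*Proof.* Almost every $x_0$ is a point of differentiability of $u$, with $F=\nabla u(x_0)\in\Sigma$, and a Lebesgue point of $\nabla u$ in $L^p$ and of $\Phi(\nabla u)$. As $\rho\to0$, the rescalings $(u(x_0+\rho x)-u(x_0))/\rho$ tend uniformly to $Fx$ on $2Q$. Rational matrices are dense in $\Sigma$ in both cases. So there are rational affine maps, with gradients in $\Sigma$, whose corresponding rescalings $A_\rho$ tend to $Fx$.

Apply Theorem D along a sequence $\rho\to0$, and replace the resulting map by $A_\rho$ inside $Q$. On $(1+12\delta)Q$, the error integral in the statement is at most $C_F\delta+o(1)$. Choose $\delta$ small, depending on $x_0$, and scale back. We obtain arbitrarily small squares about $x_0$ on which both the mean error and the relative area of the non-affine part are as small as we wish.

By Vitali's theorem, finitely many disjoint such squares cover $\Omega$ up to arbitrarily small measure. Make the modifications in these squares, and let $Z$ consist of their slightly shrunken affine parts.

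By the maximum principle, on each square $\tilde u$ takes values in the smallest coordinate rectangle containing the boundary values of $u$. For small squares this gives uniform closeness. In the degree-one case these rectangles can be taken inside $U$, so $\tilde u$ is properly homotopic to $u$. ∎

*Proof of Theorem C.* Take $\tilde u$ and $Z$ from Lemma 6.1. If $Z_0$ is given, choose the squares in $\Omega\setminus Z_0$ and add $Z_0$ to $Z$. Let $d=\operatorname{dist}(\cdot,\partial\Omega)$ and
$$q(x)=\min\Big\{d(x),\ \max_{|x'-x|\le d(x)/3}|\tilde u(x')-\tilde u(x)|\Big\}.$$
This function is continuous and positive. For small dyadic $r$, put
$$\sigma(y)=\min\Big\{r,\ \operatorname{dist}(y,\partial U),\ \inf_{x\in\Omega}\big(q(x)+|y-\tilde u(x)|\big)\Big\}.$$
By properness, $\sigma$ is a gauge. On any given compact subset of $U$ it equals $r$ once $r$ is small.

Fix a compact neighbourhood $Z'$ of $Z$ near which $\tilde u$ is locally given by one of finitely many rational affine maps. Since fibres are connected, those through $Z'$ are single points. Apply Lemma 2.1 to $\tilde u:\Omega\setminus Z'\to U\setminus\tilde u(Z')$, with tolerance
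$$\tfrac\eta2\min\{\sigma,\operatorname{dist}(\cdot,\tilde u(Z'))\}\circ\tilde u,$$
and extend by $\tilde u$ on $Z'$. This gives a continuous bijection, hence a homeomorphism, $w:\Omega\to U$. It satisfies $|w-\tilde u|\le\eta\,\sigma\circ w$.

For small $r$, the relative version of Proposition 4.1 applies with $J=J_{\tilde u}$ and $\pi=(\mathrm{id},\tilde u)_\#(J\,dx)$. We have $\varrho\le d/3$. Otherwise $\tilde u$ would stay within $7\eta s(x)<\sigma(\tilde u(x))\le q(x)$ of $\tilde u(x)$ on $\overline{B(x,d(x)/3)}$, contradicting the definition of $q$. So (4.2) applies. Since $v=\tilde u$ on $Z$,
$$\|\nabla v-\nabla\tilde u\|_{L^p(\Omega)}\le C\|M(\mathbf 1_\Omega|\nabla\tilde u|)\|_{L^p(\Omega\setminus Z)}+C_{\mathcal A}|O\setminus Z|^{1/p}.$$
The last term tends to zero as $r\to0$, for fixed $\beta$. The first tends to zero as $\beta\to0$, by the maximal theorem and Lemma 6.1. Also $|v-\tilde u|\le\sigma\circ\tilde u\le\min\{r,d\}$, so $v-u\in W_0^{1,p}$.

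We thus obtain PL homeomorphisms $v_j\to u$ uniformly and in $W^{1,p}$. By (b), $\int\theta(J_v)\le\int\theta(J_{\tilde u})$. Hence $\limsup\int\Phi(\nabla v_j)\le\int\Phi(\nabla u)$. The integrands are nonnegative and converge in measure, so they converge in $L^1$. ∎

## 7. Proof of Theorem A and Corollary B

**The cell formula.** For now, define $W_{\rm hom}$ using only PL homeomorphisms. Since $\Phi$ is a lower semicontinuous convex function of $(F,\det F)$, Jensen's inequality shows that $W_{\rm hom}$ satisfies (1.1). It also shows that every $W^{1,p}$ competitor has infinite energy when $F\notin\Sigma$. Replacing a PL competitor $v$ for $F$ by $F'F^{-1}v$ shows that $W_{\rm hom}$ is upper semicontinuous on $\Sigma$.

Let $v$ be a $W^{1,p}$ competitor of finite energy on $(0,n)^2$. Repeat $v-Fy$ periodically on $(0,ln)^2$, and extend $v$ by $Fy$ outside this square. By the maximum principle, $F^{-1}v$ is a degree-one map of $(-2,ln+2)^2$ onto itself. Apply Theorem C to it, with $\theta(t\det F)$ in place of $\theta(t)$ and $Z_0=\partial(-1,ln+1)^2$. Multiplying the approximants by $F$ gives PL competitors on $[-1,ln+1]^2$. Their energies converge, by (1.1) and dominated convergence. Therefore
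$$(ln+2)^2\,W_{\rm hom}(F)\le l^2\int_{(0,n)^2}W(y,\nabla v)\,dy+C_F\,ln.$$
Letting $l\to\infty$ proves part 3.

**The lower bound.** We use the blow-up method of Fonseca and Müller [FM]. Pass to a subsequence along which the energies converge to their lower limit, which we may assume finite. We may also assume that $W(x/\varepsilon_j,\nabla u_j)\,dx$ converges weakly-$*$ to a measure $\nu$.

By equicontinuity, $u_j\to u$ locally uniformly. The Jacobians are nonnegative, so $J_{u_j}\rightharpoonup J_u$ in $L^1_{\rm loc}$ [M2]. Convexity gives $\Phi(\nabla u)\in L^1$. At almost every $x_0$, therefore, $u$ is differentiable with $F=\nabla u(x_0)\in\Sigma$, and the rescalings of $\nu$ converge to $e\,dx$, where $e=\frac{d\nu}{dx}(x_0)<\infty$. It suffices to prove $e\ge W_{\rm hom}(F)$.

A diagonal argument gives a subsequence and radii $\rho_j\to0$ with $n_j=\rho_j/\varepsilon_j\to\infty$, such that on $2Q$
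$$\hat u_j(x)=\frac{u_j(x_0+\rho_jx)-u(x_0)}{\rho_j}\to Fx\ \text{ uniformly},\qquad W(y_j+n_jx,\nabla\hat u_j)\,dx\overset*\rightharpoonup e\,dx.$$
Here $y_j=x_0/\varepsilon_j$. Theorem D and (1.1) give maps $v_j$, equal to $Fx$ on $\partial Q$, with
$$\limsup_j\int_QW(y_j+n_jx,\nabla v_j)\,dx\le e+C_F(1+e)\delta.$$
Extend $y\mapsto Fy_j+n_jv_j((y-y_j)/n_j)$ from $y_j+n_jQ$, by $Fy$, to a lattice square of side at most $n_j+2$. By part 3,
$$W_{\rm hom}(F)\le\int_QW(y_j+n_jx,\nabla v_j)\,dx+C_F/n_j.$$
Letting $j\to\infty$ and then $\delta\to0$ proves part 1.

**The upper bound.** If $I_{\rm hom}(u)=\infty$, take $u_j=u$ and use part 1. Otherwise $\Phi(\nabla u)\in L^1$, and we take $\tilde u$ and $Z$ from Lemma 6.1.

On a square of $Z$ where $\nabla\tilde u=F$, choose a competitor $v$ on some $(0,n)^2$ whose mean energy is at most $W_{\rm hom}(F)+\beta$. Let $\varphi$ be the periodic extension of $v-Fy$. Add $\varepsilon\varphi(x/\varepsilon)$ to $\tilde u$ on every cell of the lattice $\varepsilon n\mathbb Z^2$ contained in that square. The resulting maps $\tilde u_\varepsilon\in u+W_0^{1,p}$ converge uniformly to $\tilde u$, and
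$$\limsup_{\varepsilon\to0}I_\varepsilon(\tilde u_\varepsilon)\le I_{\rm hom}(\tilde u)+\beta|\Omega|+c\int_{\Omega\setminus Z}\Phi(\nabla\tilde u).$$
As $\beta\to0$, the last two terms vanish. Moreover $\limsup I_{\rm hom}(\tilde u)\le I_{\rm hom}(u)$, by upper semicontinuity and Fatou's lemma applied to $c\Phi-W_{\rm hom}$. A diagonal sequence converges uniformly to $u$ and is bounded in $W^{1,p}$, so it converges weakly. Together with part 1, this proves part 2. ∎

For Corollary B, apply Theorem A with $W$ independent of $y$. This identifies the relaxation and gives lower semicontinuity when $W=W^{\rm qc}$. Conversely, lower semicontinuity along the recovery sequence of an affine map gives $W\le W^{\rm qc}$. Existence of minimizers follows from (1.1) by the direct method. ∎
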